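\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\WW}{\mathbb W}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\sfp}{\mathsf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Chaotic blow-up for supercritical wave equations]{Chaotic type I blow-up for energy-supercritical focusing wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

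\begin{abstract}
We show that type I singularities of
\[
\partial_{tt}u-\Delta u=|u|^{p-1}u\qquad\text{in }\RR^3
\]
can be chaotic when $p>5$ is close to $5$. For every sequence of zeros and ones we construct a positive smooth solution that blows up at a single point, at the self-similar rate, and whose successive oscillations reproduce the sequence. As a consequence, the flow in similarity variables has a compact invariant set of positive topological entropy. There are smooth compactly supported data whose type I blow-up is neither asymptotically self-similar nor asymptotically discretely self-similar. The solutions consist of five solitons, which obey a five-body problem with a logarithmic potential and fall together as they radiate.
\end{abstract}
\maketitle
{\small {\bf Keywords:} Focusing wave equation, Energy supercritical, Type I blow-up, Symbolic dynamics, Multi-solitons.}

\section{Introduction}

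We study singularities of the focusing wave equation
\begin{equation}\label{NLW}
\Box u:=\partial_{tt}u-\Delta u=|u|^{p-1}u,\qquad x\in\RR^3,
\end{equation}
in the energy-supercritical range $p>5$. The \emph{scaling flow}
\[
S_su(t,x)=e^{-\alpha s}u(e^{-s}t,e^{-s}x),\qquad \alpha:=\frac{2}{p-1},
\]
maps solutions to solutions, and is the evolution in similarity variables. A solution that blows up at time $0$ is of \emph{type I} if $\|u(t)\|_{L^\infty}\lesssim|t|^{-\alpha}$. We denote by $\mathcal T(u)$ the set of its \emph{blow-up limits} at the origin. These are the limit points of $S_su$, as $s\to+\infty$, in $C^\infty_{\rm loc}(\mathcal H)$, where
\[
\mathcal H=\big((-\infty,0]\times\RR^3\big)\setminus\{(0,0)\}.
\]

The fixed points of the scaling flow are the self-similar solutions, and much is known about them. The spatially homogeneous one is stable \cite{DS,Os}. The equation for radial profiles was studied by Kavian and Weissler \cite{KW}. Countable families of smooth profiles were found by Bizo\'n, Maison and Wasserman \cite{BMW} in dimension $3$, and by Dai and Duyckaerts \cite{DD} in every dimension $N\ge3$ for $1+\frac4{N-2}<p\le1+\frac4{N-3}$. Nonconstant profiles that are stable with finite codimension are given in \cite{GS,Ki}. In the radial simulations of \cite{BCT}, self-similar solutions describe both generic blow-up and the threshold for blow-up.

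Behind these works lies the question whether self-similar solutions account for all type I singularities. For the semilinear heat equation the answer is yes for every power, by the monotonicity formula of Giga and Kohn \cite{GK}. For \eqref{NLW}, the corresponding Lyapunov functional \cite{AM,MZ} is available only for $p\le3$. Periodic orbits of the scaling flow, called discretely self-similar solutions, occur in gravitational collapse \cite{Ch}, for defocusing wave systems and equations \cite{Ta,CIP}, and for an equation of wave map type \cite{GHW}. Eggers and Fontelos \cite{EF} discuss the further possibility of chaotic similarity dynamics, and illustrate it with a system designed for the purpose. We know of no earlier example for a scalar wave equation with a power nonlinearity.

We prove that chaotic blow-up occurs for \eqref{NLW}.

\begin{thm}\label{T:chaos}
There exists $\eps_0>0$ such that the following holds for $5<p<5+\eps_0$. There are data in $C_c^\infty(\RR^3)\times C_c^\infty(\RR^3)$ at $t=-1$ whose solution $u$ is classical on $\mathcal H\cap\{t\ge-1\}$ and satisfies
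\[
|u(t,x)|\le C(|t|+|x|)^{-\alpha},\qquad u(t,0)\ge C^{-1}|t|^{-\alpha}.
\]
The set $\mathcal T(u)$ is compact and contains no self-similar solution, and the scaling flow on $\mathcal T(u)$ has positive topological entropy.
\end{thm}

In particular $S_su$ approaches no stationary, periodic or quasi-periodic orbit. Theorem \ref{T:chaos} follows from a more precise result. Let $W(y)=(1+|y|^2/3)^{-1/2}$, so that $-\Delta W=W^5$. Let $\gamma_1$ be the identity and $\gamma_2,\gamma_3,\gamma_4$ the half-turns about the three coordinate axes. We use cylindrical coordinates $(r,\theta,z)$ on $\RR^3$.

\begin{thm}\label{T:symbolic}
There exist $\eps_0,C_0>0$ and an integer $n_*$ with the following property. Let $p=5+\eps$ with $0<\eps<\eps_0$, and let $(a_n)\in\{0,1\}^{\ZZ}$. Then \eqref{NLW} has a solution $u\in C^\infty(\mathcal H)$ such that:
\begin{enumerate}
\item[(i)] With constants depending only on $p$ and $k$,
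\[
u\ge C^{-1}(|t|+|x|)^{-\alpha},\qquad|\nabla_{t,x}^ku|\le C(k)(|t|+|x|)^{-\alpha-k}\quad(k\ge0).
\]
\item[(ii)] There is a $C^1$ curve $X(t)$, $t<0$, at distance at least $|X|/C_0$ from the coordinate axes, with $C^{-1}|t|\le|X(t)|\le C|t|$. There are scales $\lambda_j(t)\in[\eps|X|/C_0,C_0\eps|X|]$ such that, with $x_0=0$ and $x_j=\gamma_jX$ for $1\le j\le4$,
\[
\Big\|u(t)-\sum_{j=0}^4\lambda_j^{-\alpha}W\Big(\frac{\cdot-x_j}{\lambda_j}\Big)\Big\|_{L^\infty}\le C_0\,\eps\,\lambda_0^{-\alpha}.
\]
\item[(iii)] The curve $X$ meets the plane $\{z=0\}$ exactly at an increasing sequence of times $(t_n)_{n\in\ZZ}$, with $t_0=-1$ and $t_n\to0$ as $n\to+\infty$. A continuous determination of its polar angle satisfies
\begin{equation}\label{winding}
\theta(t_n)\in2\pi k_n+\Big[\frac{\pi}{16},\frac{7\pi}{16}\Big],\qquad k_n\in\ZZ,\qquad k_{n+1}-k_n=n_*+a_n.
\end{equation}
\end{enumerate}
\end{thm}

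Thus, between two crossings of the plane, the moving solitons make either $n_*$ or $n_*+1$ turns around the vertical axis, and the choice is free at every scale.

\begin{rem}
There is no countable list of type I asymptotics. The sequences $a_n=\lfloor(n+1)d\rfloor-\lfloor nd\rfloor$, $d\in[0,1]$, give a continuum of solutions whose sets $\mathcal T(u)$ are pairwise disjoint (see Subsection \ref{SS:entropy}).
\end{rem}

\begin{rem}
By adding dummy variables, Theorem \ref{T:symbolic} gives chaotic type I solutions in every dimension $N\ge3$, for the same powers. The solutions are not radial, and we make no claim of stability. The method needs $p$ close to $5$. It says nothing about $p=7$, or about radial solutions.
\end{rem}

\subsection*{Sketch of proof and outline of the article}
Put
\begin{equation}\label{mu}
M=\frac13\int|\nabla W|^2=\frac13\int W^6,\qquad\mu=\frac{M\eps}{24\pi},\qquad\nu=\sqrt{\eps/8}.
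\end{equation}
Consider distant copies of $W$, with centers $x_j$, mutual distances $d_{ij}$ and scales $\lambda_j$. At leading order they obey
\[
\dot\lambda_j=2\sum_{i\ne j}\frac{\sqrt{\lambda_j(t)\lambda_i(t-d_{ij})}}{d_{ij}}-2\mu,\qquad M\ddot x_j=-12\pi\sum_{i\neq j}\sqrt{\lambda_i\lambda_j}\,\frac{x_j-x_i}{d_{ij}^3}.
\]
The centers move at speed of order $\sqrt\mu$, so the scales can be kept near the equilibrium of the first equation. The second equation then becomes Hamiltonian, with a potential that changes by an additive constant under dilations. All its energy levels are therefore similar. Radiation makes the configuration shrink, but does not change the dynamics of its shape.

In Section \ref{S:ode} we construct symbolic dynamics for this Hamiltonian system, in a form that survives a force with small primitive. Section \ref{S:field} contains the estimates on the field of moving solitons and the linear theory. In Section \ref{S:fixed} a fixed point argument gives an exact solution with a prescribed itinerary, with no information on the long-time behavior of its size. In Section \ref{S:collapse} an energy argument shows that the size decays geometrically, and we prove the theorems.

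Several ideas come from elsewhere. The equilibrium of the scales is the one used for slightly supercritical elliptic problems \cite{DFM}. Multi-solitons of the critical wave equation were constructed in \cite{MM,JM}, and by Kadar \cite{Ka} in dimension $3$, where the inverse square force appears. Treating the wave equation with a potential as a convolution equation in time follows Beceanu and Goldberg \cite{BG}. Reading the law of motion from the momentum flux goes back to Einstein, Infeld and Hoffmann \cite{EIH}. Section \ref{S:ode} is inspired by the Sitnikov problem \cite{Mo} and by the anti-integrable limit \cite{AA}, and its symmetry is that of the dihedral problem \cite{FP}.

\section{Symbolic dynamics for the reduced system}\label{S:ode}

Nothing in this section depends on $p$.

\subsection{The reduced system}
Let $x\in\RR^3$ have positive distances $\varrho_1,\varrho_2,\varrho_3$ to the coordinate axes. Put $x_0=0$, $x_j=\gamma_jx$, $d_{ij}=|x_i-x_j|$, $\Sigma=\varrho_1^{-1}+\varrho_2^{-1}+\varrho_3^{-1}$, and
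\[
q_1=\dots=q_4=\Big(\frac3{2\Sigma}\Big)^{1/2},\quad q_0=\frac{|x|}{4q_1},\quad Q=\sum_{j=0}^4q_j,\quad U=\log|x|-\frac32\log\Sigma.
\]
The distances from $x_1$ to the other four points are $|x|,2\varrho_1,2\varrho_2,2\varrho_3$. A direct computation gives
\begin{equation}\label{balance}
\sum_{i\ne j}\frac{q_iq_j}{d_{ij}}=1\quad(0\le j\le4),\qquad\sum_{i\ne1}q_1q_i\frac{x_1-x_i}{d_{1i}^3}=\frac14\nabla U(x).
\end{equation}
The reduced system, with time variable $\sigma$, is
\begin{equation}\label{ODE}
Y''=-\nabla U(Y),\qquad H=\tfrac12|Y'|^2+U(Y).
\end{equation}
The dilation $Y\mapsto\Lambda Y(\cdot/\Lambda)$ preserves \eqref{ODE} and adds $\frac52\log\Lambda$ to $H$. Write $Y=(\xi,z)$ with $\xi=re^{i\theta}$. Then
\[
U=\tfrac32\log r+\tilde U,\qquad\tilde U=\tfrac12\log(r^2+z^2)-\tfrac32\log\Big(1+\frac r{\varrho_1}+\frac r{\varrho_2}\Big).
\]

The planar motion in the potential $\frac32\log r$ conserves $I=(E,L)$, where $E=\frac12|\xi'|^2+\frac32\log r$ and $L=r^2\theta'$. On noncircular orbits with $L>0$ we use the usual angle variables $\varphi=(\varphi_1,\varphi_2)$, normalized by $\varphi=(0,\theta)$ at a pericenter. They satisfy $\varphi'=\omega(I)$ for the planar motion.

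Set $\Omega(I)=e^{-E}\omega(I)$. A dilation multiplies $\Omega$ by $\Lambda^{-5/2}$. The ratio $\omega_2/\omega_1$ is not constant: it tends to $1/\sqrt2$ for nearly circular orbits and to $1/2$ for nearly radial ones, as in the proof of Bertrand's theorem \cite[\S8]{Ar}. Hence we can fix $I_*$ at which $\Omega$ is a local diffeomorphism.

For a large parameter $w$, consider the box
\begin{equation}\label{box}
|I-I_*|_\infty\le w^{-1/2},\qquad|\varphi_1|\le\eta,\qquad|\varphi_2-\tfrac\pi4|\le\tfrac\pi8.
\end{equation}
Here $\eta\in(0,1)$ is independent of $w$, and so small that $|\theta-\varphi_2|\le\pi/16$ on the box. On the box, $r'$ has the sign of $\varphi_1$.

\subsection{One passage through the horizontal plane}
Let $Y$ solve \eqref{ODE} with $H=w^2/2$, $z(0)=0$, and $(I,\varphi)(0)$ in \eqref{box}. Angles are lifted continuously to $\RR$.

\begin{lem}\label{L:passage}
For large $w$, the solution avoids the axes up to the nearest zeros $\sigma^-<0<\sigma^+$ of $z'$, and $zz''<0$ at $\sigma^\pm$. Let $(I^\pm,\varphi^\pm)$ be the values of $(I,\varphi)$ at $\sigma^\pm$, and let $\Theta=\sqrt{2\pi}\,e^{w^2/2}$. Uniformly on \eqref{box}, $|z(\sigma^\pm)|\simeq\Theta$ and
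\begin{gather}
I^\pm=I(0)+O\Big(\frac{\log w}w\Big),\qquad\varphi^\pm=\pm\frac\Theta2\Omega(I^\pm)+O(\Theta^{1/2}),\label{twist}\\
E^+-E^-=6r'(0)\frac{\log w}w+O\Big(\frac1w\Big),\qquad L^+-L^-=\frac{\Psi(\xi(0))+o(1)}w.\label{kick}
\end{gather}
Here $\Psi$ is continuous and has the sign of $\theta-\frac\pi4$ for $0<\theta<\frac\pi2$.
\end{lem}

\begin{proof}
By symmetry it suffices to treat $\sigma\ge0$ and $z'(0)>0$. We work as long as $z'\ge0$ and $I$ stays in a fixed small neighborhood of $I_*$. The estimates below show that the second condition never fails. In particular $r\simeq1$ and $|\xi'|\lesssim1$.

The region $z\le1$ is crossed in time $O(1/w)$, away from the axes. For $z\ge1$,
\[
\tilde U=\log z-\frac{3r}z+O(z^{-2}),\qquad\partial_z\tilde U=\frac1z+O(z^{-2}),\qquad\partial_\theta\tilde U=O(z^{-3}),
\]
and the first expansion can be differentiated in $\xi$. Hence
\begin{equation}\label{slow}
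E'=\frac{3r'}{\jb z}+O(\jb z^{-2}),\quad L'=-\partial_\theta\tilde U=O(\jb z^{-3}),\quad\varphi'=\omega(I)+O(\jb z^{-1}).
\end{equation}

For $\sigma\le1$, conservation of $H$ gives $z'=w+O(\log w/w)$, and $r''=O(1)$. Integrating \eqref{slow}, with dominated convergence for $L$, we get
\[
E(1)-E(0)=3r'(0)\frac{\log w}w+O\Big(\frac1w\Big),\qquad w\big(L(1)-L(0)\big)=-\int_0^\infty\partial_\theta\tilde U(\xi(0),z)\,dz+o(1).
\]
Put $\Psi(\xi)=-\int_\RR\partial_\theta\tilde U(\xi,z)\,dz$. We have $\varrho_1^{-1}+\varrho_2^{-1}=g(\sin^2\theta)+g(\cos^2\theta)$, where $g(s)=(r^2s+z^2)^{-1/2}$ is strictly convex. This gives the sign of $\Psi$.

For $\sigma\ge1$ we have $z''=-z^{-1}(1+O(z^{-1}))$. Thus $z'(\sigma)^2\ge\log(z(\sigma_2)/z(\sigma))$ for $\sigma\le\sigma_2$, and therefore $\int_{\sigma_1}^{\sigma_2}z^{-2}d\sigma\lesssim z(\sigma_1)^{-1}$ for $1\le\sigma_1\le\sigma_2$. Since $(E-3r/z)'=3rz'/z^2+O(z^{-2})$, it follows that
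\begin{equation}\label{adiab}
|E(\sigma_2)-E(\sigma_1)|\lesssim z(\sigma_1)^{-1},\qquad|L(\sigma_2)-L(\sigma_1)|\lesssim z(\sigma_1)^{-2}.
\end{equation}
As $z(1)\simeq w$, this closes the bootstrap. Moreover $z$ is bounded by conservation of $H$, so $z'$ vanishes at a finite time $\sigma^+$. We have proved \eqref{kick} and the first part of \eqref{twist}.

By conservation of $H$, $z_+:=z(\sigma^+)=e^{w^2/2-E^+}+O(1)$. The time spent in $z\le\sqrt{z_+}$ is $O(\sqrt{z_+})$. For $z\ge\sqrt{z_+}$ we have $z'^2=2\log(z_+/z)(1+O(z_+^{-1/2}))$, and $\varphi'=\omega(I^+)+O(z_+^{-1/2})$ by \eqref{slow} and \eqref{adiab}. Since $\int_0^1(2\log(1/s))^{-1/2}ds=\sqrt{\pi/2}$, the second part of \eqref{twist} follows.
\end{proof}

\subsection{Shooting method}
We now put the construction of orbits with a given itinerary in the form of a fixed point problem. For $\delta_0,\sigma_0>0$, let $\mathcal Z$ be the set of Lipschitz maps $\zeta:[-\sigma_0,\sigma_0]\to\RR^3$ with $\zeta(0)=0$ and $|\zeta|\le\delta_0$, with the uniform topology.

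\begin{prop}\label{P:paths}
There exist $\delta_0,\sigma_0,c>0$, an integer $n_*$ and a compact box $\mathcal B\subset\RR^5$ with the following property. Let $\nu>0$ and $(a_n)\in\{0,1\}^\NN$. To each $(\sfp,\zeta)\in\mathcal B^\NN\times\mathcal Z^\NN$ one can associate $\sfp^*\in\mathcal B^\NN$, numbers $\Lambda_n>0$, adjacent intervals $\cI_n\ni t_n$ $(n\ge0)$, and a curve $X\in C^{1,1}_{\rm loc}((-\infty,T))$, where $T=\lim t_n\le\infty$. They depend continuously on $(\sfp,\zeta)$ for the product topologies (for $X$, in $C^1$ on each $(-\infty,t_n]$). With $D=|X|$:
\begin{enumerate}
\item[(a)] $X$ is constant near $-\infty$, its distance to the axes is at least $cD$, and
\[
|\dot X|\lesssim\nu,\qquad D|\ddot X|\lesssim\nu^2\big(1+\sup_n\|\zeta_n'\|_\infty\big).
\]
On $\cI_n$, $D\simeq\Lambda_n\simeq\Lambda_{n+1}$. Both components of $\cI_n\setminus\{t_n\}$ have length between $c\Lambda_n/\nu$ and $\sigma_0\Lambda_n/\nu$.
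\item[(b)] If $\sfp^*=\sfp$, then
\begin{equation}\label{forced}
\ddot X+\nu^2\nabla U(X)=\frac{\nu^2}{\Lambda_n}\,\zeta_n'\Big(\frac{\nu(t-t_n)}{\Lambda_n}\Big)\quad\text{on }\cI_n.
\end{equation}
Moreover $z(t_n)=0$, $|z(t)|\ge c\nu\dist(t,\{t_n\})$ for $t\ge t_0$, \eqref{winding} holds for $n\ge0$, and $\max_{[t_n,t_{n+1}]}Q(X)\ge2Q(X(t_n))$.
\end{enumerate}
All implicit constants are absolute.
\end{prop}

\begin{proof}
\step{Step 1. Arcs.} Let $\mathcal B$ be the set of $(I,\varphi,\vartheta)$ with $(I,\varphi)$ in \eqref{box} and $|\vartheta|\le\eta_1$. We first choose $w$ large, then $\eta_1$ small, and then $\delta_0$ small.

For $\sfp_n=(I_n,\varphi_n,\vartheta_n)$, let $Y_n$ solve $Y_n''=-\nabla U(Y_n)+\zeta_n'$. Its data at $\sigma=0$ are given by $(I_n,\varphi_n)$, $z=0$, $(-1)^nz'>0$ and $H=w^2/2$. We consider $Y_n$ on $[\sigma^-+\vartheta_n,\sigma^+]$, where $\sigma^\pm$ are the times of Lemma \ref{L:passage} for the unforced solution. The constant $\sigma_0$ is chosen so that $[-\sigma_0,\sigma_0]$ contains all these intervals. Using $Y_n'-\zeta_n$ as an unknown, we see that $Y_n$ depends continuously on $(\sfp_n,\zeta_n)$ in $C^1$, and is $O(\delta_0)$-close in $C^1$ to the unforced solution.

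At each end of the arc, dilate the state so that $H=w^2/2$. Denote by $(I_n^\pm,\varphi_n^\pm)$ its coordinates, lifted by proximity to the unforced ones, and by $v_n^\pm$ the value of $z'$. Since $\partial_zU\ne0$ there, these five numbers and the sign of $z$ determine the state up to dilation.

\step{Step 2. Matching conditions.} Fix $\mathbf n=(n',n_*)\in\ZZ^2$ within distance $1$ of $\Theta\,\Omega(I_*)/2\pi$. We want
\begin{equation}\label{match}
I_n^+=I_{n+1}^-,\quad v_n^+=v_{n+1}^-,\quad\Delta_n:=\varphi_n^+-\varphi_{n+1}^--2\pi\big(\mathbf n+(0,a_n)\big)=0\qquad(n\ge0).
\end{equation}
With $\Omega^{-1}$ the local inverse of $\Omega$, define
\begin{align*}
A_n&=\Omega^{-1}\Big(\Omega(I_*)+\Theta^{-1}\Delta_n+\tfrac12\Omega(I_n^+)-\tfrac12\Omega(I_{n+1}^-)\Big)-I_*&&(n\ge0),\\
G_n&=A_n-A_{n-1}+I_{n-1}^+-I_n^-,\qquad J_n=(-1)^n(v_n^--v_{n-1}^+)&&(n\ge1),
\end{align*}
and $G_0=\varphi_0-(0,\frac\pi4)$, $J_0=\vartheta_0$. If all $A_n,G_n,J_n$ vanish, then \eqref{match} holds.

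We claim that each of the five components of $(A_n,G_n,J_n)$ is positive when the corresponding component of $\sfp_n$ is maximal, and negative when it is minimal. Suppose first that all $\zeta_n$ and $\vartheta_n$ vanish. Then \eqref{twist} gives
\[
A_n=I_n^+-I_*+O(\Theta^{-1/2})=I_n-I_*+O\Big(\frac{\log w}w\Big),\qquad G_n=I_n^+-I_n^-+O(\Theta^{-1/2})\quad(n\geq1).
\]
With \eqref{kick}, this proves the claim for $A_n$ and $G_n$ when $w$ is large. By compactness it persists for small $\eta_1$ and $\delta_0$. When $\zeta=0$, $J_n$ has the sign of $\vartheta_n$, because $zz''<0$ at $\sigma^-$. This persists on $|\vartheta_n|=\eta_1$ for small $\delta_0$, and the claim is proved.

Let $\sfp_n^*$ be the nearest point of $\mathcal B$ to $\sfp_n-(A_n,G_n,J_n)$. If $\sfp^*=\sfp$, the claim shows that every $\sfp_n$ is interior. Hence \eqref{match} holds.

\step{Step 3. The curve.} Let $\Lambda_0=1$ and $t_0=0$. Choose $\Lambda_{n+1}$ so that $\Lambda_{n+1}Y_{n+1}$ starts at the height $z$ at which $\Lambda_nY_n$ ends. Choose $t_{n+1}$ so that the domains $\cI_n$ of the arcs $t\mapsto\Lambda_nY_n(\nu(t-t_n)/\Lambda_n)$ are adjacent.

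On the last unit of $\sigma$-time of the $n$-th arc, add to $(\log r,\theta,z)$ the cubic Hermite polynomial that makes the junction with the next arc $C^1$, the angle of the next arc being shifted by $2\pi(n_*+a_n)$. In the same way, join the beginning of the first arc to a constant curve. This defines $X$. The corrections are made where $|z|$ is large and they keep $r>0$, so (a) follows by compactness.

If \eqref{match} holds, the corrections at the junctions vanish, and (b) follows. For the last assertion of (b), note that $Q(Y_n(0))\lesssim1$ and $Q(Y_n(\sigma^+))\gtrsim\Theta$, with constants independent of $w$.
\end{proof}

\section{Properties of the field of moving solitons}\label{S:field}

From now on $p=5+\eps$ with $\eps>0$ small, and $\mu,\nu$ are given by \eqref{mu}. Put $V=5W^4$, $Z_0=\frac12W+y\cdot\nabla W$, and $Z_l=\partial_lW$ for $l=1,2,3$. Then $-\Delta Z_l=VZ_l$, and integration by parts gives
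\begin{equation}\label{integrals}
\int W^5=4\pi\sqrt3,\quad\int VZ_0=-2\pi\sqrt3,\quad\int W^5Z_0=0,\quad\int Z_0W^5\log W=\frac M4.
\end{equation}
We use two classical facts.
\begin{itemize}
\item[(F1)] The solutions of $-\Delta\phi=V\phi$ in $\dot H^1(\RR^3)$ are the linear combinations of the $Z_l$ \cite{BE}.
\item[(F2)] For real $\sigma\ne0$, a solution of $-\Delta\phi-V\phi=\sigma^2\phi$ satisfying a Sommerfeld radiation condition is zero \cite{Ag}.
\end{itemize}
The retarded solution of $\Box u=g$ is
\[
\cR g(t,x)=\frac1{4\pi}\int\frac{g(t-|x-x'|,x')}{|x-x'|}\,dx'.
\]
The energy inequality and the strong Huygens principle give
\begin{equation}\label{huygens}
\|\nabla_{t,x}\cR g(t)\|_{L^2(B(x,b))}\le\int_0^\infty\|g(t-\rho)\|_{L^2(\{x':\,||x'-x|-\rho|\le b\})}\,d\rho.
\end{equation}

\subsection{The ansatz}\label{SS:ansatz}
Let $\sqrt\mu\le\delta\le1$. Let $X$ be a curve given by Proposition \ref{P:paths}, with $\|\zeta_n'\|_\infty\le\delta/\eps$ for all $n$. We do not assume $\sfp^*=\sfp$. Put $x_0=0$, $x_j=\gamma_jX$, and
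\[
\lambda_j=\mu\,q_j(X)^2e^{2\beta_j},\qquad\text{where}\quad\|\beta_j\|_\infty+\|D\dot\beta_j\|_\infty\le\delta.
\]
Then
\begin{equation}\label{adm}
\lambda_j\simeq\mu D,\qquad d_{ij}\simeq D,\qquad|\dot x_j|\lesssim\sqrt\mu,\qquad m_j:=(\dot\lambda_j,\lambda_j\ddot x_j)=O(\delta\mu).
\end{equation}
The inner variables $\tau_j=\int_{t_0}^tdt/\lambda_j$ and $y_j=(x-x_j)/\lambda_j$ range over $\RR\times\RR^3$. For a function $h(\tau,y)$ we write
\[
[h]_j(t,x)=\lambda_j^{-\alpha-2}h(\tau_j,y_j),\qquad W_j=\lambda_j^{-\alpha}W(y_j),\qquad\WW=\sum_{j=0}^4W_j.
\]
Let $\cE$ be the space of measurable $h(\tau,y)$ with $\|h\|:=\|\jb y^{7/2}h\|_{L^\infty}<\infty$. Fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$. Put $R=\mu^{-1/2}$, $\chi_R=\chi(\cdot/R)$, $r_j=|x-x_j(t)|$, and
\[
\varpi=\sum_j\frac{(\mu(D+r_j))^{1-\alpha}}{\mu D+r_j},\qquad\Gamma=\Big(1-\sum_j\chi_R(y_j)\Big)\varpi^p.
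\]
For $\|h_j\|\le B\mu$ and $\|k\|_{L^\infty}\le B$, we define on $(-\infty,T)\times\RR^3$
\begin{equation}\label{ansatz}
u=\sum_j\cR\big[\chi_R(W^5+h_j)\big]_j+\cR(k\Gamma).
\end{equation}

Implicit constants may depend on $B$, which will be an absolute constant. They do not depend on $\eps$, $\delta$ or the other data. The symbol $o(\cdot)$ refers to $\eps\to0$ and is uniform in the same sense. All our estimates are scale invariant. We say that a time is \emph{normalized} if $D\simeq1/\mu$, that is $\lambda_j\simeq1$, at this time. This property persists on intervals of length $O(1/\mu)$, and on any bounded number of consecutive intervals $\cI_n$.

\subsection{Comparison with a sum of solitons}

\begin{lem}\label{L:field}
For small $\eps$ we have $|u|\le C\varpi$, with $C$ independent of $B$. At a normalized time, for every unit ball $\mathsf B\subset\{|x|\le3D\}$,
\begin{gather}
\|u-\WW\|_{L^\infty(\RR^3)}+\|\nabla_{t,x}(u-\WW)\|_{L^2(\mathsf B)}\lesssim\mu,\qquad\|\nabla_{t,x}\cR[\chi_Rh]_j\|_{L^2(\mathsf B)}\lesssim\|h\|,\label{uloc}\\
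\Big\|\nabla_{t,x}\Big(u-\WW-\sum_j\cR[\chi_Rh_j]_j\Big)\Big\|_{L^2(|x|\le3D)}\lesssim\delta\sqrt\mu+\mu^{3/4}.\label{bigball}
\end{gather}
\end{lem}

\begin{proof}
\step{Step 1. The Li\'enard--Wiechert formula.} Given $(t,x)$ and $x'$, let $t'$ solve $t-t'=|x-x'-x_j(t')|$. Put
\[
v=\dot x_j(t'),\qquad\mathbf r=x-x'-x_j(t')-(t-t')v,\qquad\mathbf r_0=x-x'-x_j(t).
\]
A change of variables gives
\begin{equation}\label{LW}
\cR g(t,x)=\frac1{4\pi}\int\frac{g(t',x_j(t')+x')}{\mathsf d}\,dx',\qquad\mathsf d=\big(|\mathbf r|^2-|\mathbf r\times v|^2\big)^{1/2}.
\end{equation}
Both $\mathsf d$ and $t-t'$ are equal to $|\mathbf r_0|(1+O(\sqrt\mu))$.

\step{Step 2. Global bounds.} Suppose that
\begin{equation}\label{tube}
|g|\le\one_{r_j\le D}\,[(A+|y|)^{-\kappa}]_j,\qquad A\in\{1,R\},\quad\kappa\in\{\tfrac72,5\}.
\end{equation}
Let $t_*$ be the value of $t'$ for $x'=0$. Since $|\dot D|\lesssim\sqrt\mu$, the backward cone from $(t,x)$ meets the support of $g$ only at times $t_*+O(D(t_*))$, where $\lambda_j\simeq\mu D(t_*)$. Also $|D(t_*)-D(t)|\le r_j$. Thus \eqref{LW} gives
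\begin{equation}\label{tubebound}
|\cR g|\lesssim A^{3-\kappa}\,\frac{(\mu(D+r_j))^{1-\alpha}}{A\mu D+r_j}.
\end{equation}
Next, $p\alpha=\alpha+2$, so that
\begin{equation}\label{Gamma}
\Gamma\lesssim\sum_j\one_{r_j\le D}[(R+|y|)^{-5}]_j+\Gamma_\infty,\qquad\Gamma_\infty=\mu^{3-\alpha}(D+|x|)^{-\alpha-2}.
\end{equation}
We have $\cR(|x|^{-\alpha-2})\simeq|x|^{-\alpha}$. If $|x|\le D(t)$, then $D(t')+|x'|\gtrsim D(t)+|x'|$ at all points $(t',x')$ of the backward cone from $(t,x)$. Hence $\cR\Gamma_\infty\lesssim\mu^{3-\alpha}(D+|x|)^{-\alpha}$. With \eqref{tubebound},
\begin{equation}\label{RGamma}
\cR\Gamma\lesssim\mu^{3/2-\alpha}(D+|x|)^{-\alpha}\lesssim\sqrt\mu\,\varpi.
\end{equation}
This proves $|u|\le C(1+B\sqrt\mu)\varpi$.

\step{Step 3. Retardation.} Let $t$ be normalized, $|x|\le3D$ and $|x'|\lesssim R$. We have $\mathbf r-\mathbf r_0=x_j(t)-x_j(t')-(t-t')\dot x_j(t')$, $|\ddot x_j|\lesssim\delta\mu$ and $|\nabla_{t,x}t'|\lesssim1$. Therefore
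\[
\big|\mathsf d-|\mathbf r_0|\big|+|\mathbf r_0|\,\big|\nabla_{t,x}(\mathsf d-|\mathbf r_0|)\big|\lesssim\mu|\mathbf r_0|+\delta\mu|\mathbf r_0|^2.
\]
For $g=[\chi_RW^5]_j$, the function $g(t,x_j(t)+x')$ is $O(\jb{x'}^{-5})$, and its time derivative is $O(\delta\mu\jb{x'}^{-5})$. Compare \eqref{LW} with the Newtonian potential of $g(t)$. The latter differs from $W_j$ by the potential of $[(1-\chi_R)W^5]_j$, whose mass is $O(\mu)$. We obtain
\begin{equation}\label{retard}
|\cR g-W_j|\lesssim\mu,\qquad|\nabla_{t,x}(\cR g-W_j)|\lesssim\mu\jb{y_j}^{-2}+\delta\mu\jb{y_j}^{-1}.
\end{equation}
With \eqref{tubebound} and \eqref{RGamma}, this gives $|u-\WW|\lesssim\mu$ for $|x|\le3D$. For $|x|\ge3D$, both $u$ and $\WW$ are $O(\mu)$.

\step{Step 4. Energy bounds.} We apply \eqref{huygens} to balls contained in $\{|x|\le3D\}$. For a source as in \eqref{tube}, only $\rho\lesssim1/\mu$ contributes. If $b=1$, the integrand is
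\[
O\Big(\big(A+\big|\rho-|x-x_j(t-\rho)|\big|\big)^{1-\kappa}\Big),
\]
so the integral is $O(A^{2-\kappa})$. If $b=3D$, the integral is $O(\mu^{-1}A^{3/2-\kappa})$, which is $O(\mu^{3/4})$ for $(A,\kappa)=(R,5)$. The source $\Gamma_\infty$ contributes $O(\mu^3b^{1/2})$. Together with \eqref{retard}, these bounds give \eqref{uloc} and \eqref{bigball}.
\end{proof}

We next identify the terms of order $\mu$ near a soliton. For bounded $m=(m^0,m'):\RR\to\RR\times\RR^3$, write $\rho=|y-y'|$ and $\mathbf e=(y-y')/\rho$, and define
\begin{align*}
\cM m(\tau,y)&=\frac1{4\pi}\int\frac1\rho\int_0^\rho\Big((VZ_0)(y')\,m^0(\tau-s)-(\rho-s)\nabla(W^5)(y')\cdot m'(\tau-s)\Big)ds\,dy'\\
&=\frac1{4\pi}\int\!\!\int_0^1\Big((VZ_0)(y')\,m^0(\tau-s\rho)-sW^5(y')\,\mathbf e\cdot m'(\tau-s\rho)\Big)ds\,dy'.
\end{align*}
The second form follows by integrating by parts in $y'$. It shows that $\cM m=\int_0^\infty\mathsf k(s,y)m(\tau-s)\,ds$, where $y\mapsto\mathsf k(\cdot,y)$ is bounded and Lipschitz with values in $L^1$, and
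\begin{equation}\label{moment}
\int_0^\infty s|\mathsf k(s,y)|\,ds\lesssim\jb y.
\end{equation}
For constant $m$, we get from \eqref{integrals} and $\operatorname{div}_y\mathbf e=2/\rho$ that
\begin{equation}\label{pairing}
\int VZ_0\,\cM m=3\pi m^0,\qquad\int V\nabla W\,\cM m=Mm'.
\end{equation}
In the inner variables of the $j$-th soliton, put
\[
\cR_jh=\one_{|y|\le2R}\,\lambda_j^\alpha\cR[\chi_Rh]_j,\qquad\mathcal N_j=\one_{|y|\le2R}\big(|\lambda_j^\alpha u|^p-W^5\big).
\]
By \eqref{tubebound}, $|\cR_jh|\lesssim\jb y^{-1}\|h\|$.

\begin{lem}\label{L:expansion}
In $\cE$, $\mathcal N_j=V(\cR_jh_j+\cM m_j)+f_j+o(\mu)$, where
\begin{gather*}
f_j=V(\Phi_j+F_j)+\eps W^5\log W,\\
\Phi_j=\frac1{8\pi}\int\frac{|\dot x_j\times\mathbf e|^2}\rho W^5(y')\,dy',\qquad F_j=\sqrt3\sum_{i\ne j}\frac{\sqrt{\lambda_j(t)\lambda_i(t-d_{ij}(t))}}{d_{ij}(t)}.
\end{gather*}
\end{lem}

\begin{proof}
On $|y|\le2R$ we have $\lambda_j^\alpha u=W+\phi$, with $|\phi|\lesssim\mu\ll W$ by Lemma \ref{L:field}. By Taylor's formula, $\mathcal N_j=\one_{|y|\le2R}V\phi+\eps W^5\log W+o(\mu)$ in $\cE$. All terms in the statement are $O(\mu\jb y^{-4})$, and $4>\frac72$. It therefore suffices to prove that $\phi=\cR_jh_j+\cM m_j+\Phi_j+F_j+o(\mu)$ for bounded $y$.

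Translate and rescale so that $t=\tau=0$, $x_j(0)=0$ and $\lambda_j(0)=1$. By \eqref{LW} and \eqref{integrals}, the terms $i\ne j$ of \eqref{ansatz} contribute $F_j+o(\mu)$. By \eqref{RGamma}, the last term contributes $O(\mu^{3/2})$.

Let $g=[\chi_RW^5]_j$, $v=\dot x_j(0)$ and $g^0(t,x)=(\chi_RW^5)(x-vt)$. Formula \eqref{LW} for uniform motion gives $\cR g^0(0,y)=W+\Phi_j+o(\mu)$. At the point $(-\rho,y')$, both $g$ and $g^0$ vanish unless $\rho\lesssim R$, and
\[
x_j(-\rho)+v\rho=\int_0^\rho(\rho-s)\ddot x_j(-s)\,ds=O(\mu\rho^2),\qquad1-\lambda_j(-\rho)=\int_0^\rho\dot\lambda_j(-s)\,ds=O(\mu\rho).
\]
Hence $\rho^{-1}|g-g^0|(-\rho,y')\lesssim\mu\jb{y'}^{-5}$. For bounded $y'$, Taylor's formula shows that $(g-g^0)(-\rho,y')$ equals the inner integral in the first formula for $\cM m_j$, up to $o(\mu)$. Thus $\cR(g-g^0)=\cM m_j+o(\mu)$.
\end{proof}

\subsection{Inversion of the linearized operator}
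Define $\ell h=(\ell_0h,\ell'h):\RR\to\RR\times\RR^3$ by $\ell_lh(\tau)=\int h(\tau)Z_l\big/\int VZ_l^2$. We will impose the modulation law $m_j=\ell h_j$. Unlike an orthogonality condition, it loses no derivative. It leads to the following bounded operators on $\cE$:
\[
Nh=V(\cR h+\cM\ell h),\qquad N_jh=V(\cR_jh+\cM\ell h).
\]
Their values are $O(\jb y^{-4}\|h\|)$.

\begin{lem}\label{L:compact}
Let $N^{(n)}$ be either $N$, or the operator $N_j$ for a sequence of data with $\eps\to0$ and arbitrary origins of $\tau$. If $h_n\rightharpoonup h$ weakly-$*$ in $\cE$, then $N^{(n)}h_n\rightharpoonup Nh$, and $(N^{(n)})^2h_n\to N^2h$ locally uniformly. Consequently $\|N_j^2-N^2\|+\|N_j^3-N^3\|=o(1)$.
\end{lem}

\begin{proof}
Normalize so that $t=0$, $x_j=0$ and $\lambda_j=1$ at $\tau=0$. By \eqref{adm}, the map $(\tau,y)\mapsto(t,x)$ tends to the identity in $W^{1,\infty}_{\rm loc}$. On a given compact set, the sources at times $t<-A$ contribute $O(A^{-3/2})$ to the retarded potential, uniformly in $n$. This gives the weak convergence. By the properties of $\mathsf k$, $\cM\ell h_n$ converges locally uniformly and is uniformly Lipschitz in $y$.

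By the energy inequality, $N^{(n)}h_n$ is therefore, on compact sets, the sum of a sequence bounded in $L^\infty_\tau H^1_y$ and of an arbitrarily small error in $L^\infty$. We apply the energy inequality again, one derivative higher. Up to such an error, the retarded potential of $N^{(n)}h_n$ is locally bounded in $L^\infty H^2\cap W^{1,\infty}H^1$. It is thus precompact for locally uniform convergence, and the second assertion follows.

For the last assertion, argue by contradiction. By the decay $\jb y^{-4}$, a lower bound for the norm of $(N_j^l-N^l)h_n$, with $l\in\{2,3\}$ and $\|h_n\|\le1$, is achieved at bounded $y$. Translate in $\tau$ and extract a weak-$*$ limit.
\end{proof}

\begin{prop}\label{P:linear}
\begin{enumerate}
\item[(a)] The operator $1-N$ is invertible on $\cE$, and its inverse is weakly-$*$ continuous on bounded sets.
\item[(b)] For small $\eps$, $\mathcal P_j:=(1-N)^{-1}+N_j-N$ is invertible, and $\mathcal P_j(1-N_j)=1+o(1)$.
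\item[(c)] $\mathcal P_jf_j=h_j^0+o(\mu)$, where $\|h_j^0\|+\|\nabla_yh_j^0\|\le C\mu$ and $\|\partial_\tau h_j^0\|\le C\mu^{3/2}$, with $C$ independent of $B$. Moreover
\begin{equation}\label{ellh0}
\ell_0h_j^0=\tfrac2{\sqrt3}F_j-2\mu,\qquad\ell'h_j^0=0.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
\step{Step 1. Fixed frequency.} Let $\cE_0$ be the complexified space of the elements of $\cE$ that do not depend on $\tau$. For $h\in\cE_0$ and $\sigma\in\RR$, write $N(e^{i\sigma\tau}h)=e^{i\sigma\tau}\hat N_\sigma h$, and define $\hat\cR_\sigma$ in the same way. The operators $\hat N_\sigma$ and $V\hat\cR_\sigma$ are compact on $\cE_0$. For $\sigma\ne0$, the first formula for $\cM$ and the identity $\hat\cR_0VZ_l=Z_l$ give
\[
1-\hat N_\sigma=(1-V\hat\cR_\sigma)\Big(1-\frac1{i\sigma}VZ_0\ell_0+\frac1{\sigma^2}\sum_{l=1}^3VZ_l\ell_l\Big).
\]
The first factor is injective by (F2). So is the second, since $\ell_l(VZ_{l'})=\delta_{ll'}$ and the numbers $1-(i\sigma)^{-1}$ and $1+\sigma^{-2}$ are nonzero.

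If $(1-\hat N_0)h=f$, pairing with the $Z_l$ and using \eqref{pairing} gives
\begin{equation}\label{solv}
-3\pi\,\ell_0h=\int fZ_0,\qquad-M\ell'h=\int f\nabla W.
\end{equation}
If $f=0$, then $\ell h=0$. By (F1), $h$ is then a combination of the $VZ_l$, so $h=0$. Hence $1-\hat N_\sigma$ is invertible for every real $\sigma$.

\step{Step 2. Proof of (a).} Let $h=Nh$ and $\sigma\in\RR$. Convolve $h$ in $\tau$ with a Schwartz function whose spectrum lies in $[\sigma-\eta,\sigma+\eta]$, and write the result as $e^{i\sigma\tau}g$. By Bernstein's inequality, $\|g(\tau-s)-g(\tau)\|\le\min(2,\eta s)\|g\|$ for $s\geq0$. Inserting this in the equation gives $\|(1-\hat N_\sigma)g(\tau)\|\le o_{\eta\to0}(1)\|g\|$. So $g=0$ for small $\eta$. As $\sigma$ is arbitrary, $h=0$.

Suppose now that $\|h_n\|=1$ and $(1-N)h_n\to0$. Then $\|N^2h_n\|\to1$. After a translation in $\tau$, Lemma \ref{L:compact} gives a nonzero weak-$*$ limit $h=Nh$, which is impossible. Hence $\|h\|\lesssim\|(1-N)h\|$.

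By Step 1, the range of $1-N$ contains the trigonometric polynomials in $\tau$. Every element of $\cE$ is a weak-$*$ limit of a bounded sequence of these (periodize and take Fej\'er means). So $1-N$ is onto. The continuity of the inverse follows from that of $N$, by weak-$*$ compactness and uniqueness.

\step{Step 3. Proof of (b) and (c).} We have $\mathcal P_j=1+N_j+(1-N)^{-1}N^2$. By Lemma \ref{L:compact},
\[
\mathcal P_j(1-N_j)=1+(N^2-N_j^2)+(1-N)^{-1}(N^3-N^2N_j)=1+o(1).
\]
Likewise $(1-N_j)\mathcal P_j=1+o(1)$, which proves (b).

Let $h_j^0(\tau)=(1-\hat N_0)^{-1}f_j(\tau)$. By \eqref{adm}, $f_j$ satisfies the bounds stated for $h_j^0$. Hence so does $h_j^0=f_j+\hat N_0h_j^0$. These bounds imply $N_jh_j^0=\hat N_0h_j^0+o(\mu)$, so $\mathcal P_jf_j=h_j^0+o(\mu)$ by (b).

Finally, $f_j$ is even in $y$. The integral $\int VZ_0\Phi_j$ is a rotation invariant quadratic form in $\dot x_j$. Averaging over directions, it equals $\frac13|\dot x_j|^2\int VZ_0W=0$. Now \eqref{ellh0} follows from \eqref{solv}, \eqref{integrals} and \eqref{mu}.
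\end{proof}

We also need to invert the linearized equation for the scales. With $q_j=q_j(X(t))$, let
\[
(\mathcal L\beta)_j=q_j^2\dot\beta_j-\beta_j-(\mathcal D\beta)_j,\qquad(\mathcal D\beta)_j(t)=\sum_{i\ne j}\frac{q_iq_j}{d_{ij}}\,\beta_i(t-d_{ij}).
\]

\begin{lem}\label{L:delay}
For small $\eps$ and bounded $f$ on $(-\infty,T)$, the equation $\mathcal L\beta=f$ has a unique bounded solution, and $\|\beta\|_\infty+\|D\dot\beta\|_\infty\lesssim\|f\|_\infty$.
\end{lem}

\begin{proof}
Let $(\mathcal Gf)_j(t)=\int_t^T\exp\big(-\int_t^{t'}q_j^{-2}\big)\,q_j^{-2}f_j\,dt'$. Since $q_j^2\simeq D$ and $\int^Tdt/D=\infty$, the kernel has mass $1$. The equation is equivalent to $(1+\mathcal A)\beta=-\mathcal Gf$, where $\mathcal A=\mathcal G\mathcal D$.

By \eqref{balance}, $(\mathcal A\beta)_j(t)$ is the average of $\beta$ against a probability measure on $\{0,\dots,4\}\times(-\infty,T)$. For each $i\ne j$, this measure dominates $c\,dt'/D(t)$ on $\{i\}\times[t-cD(t),t+2D(t)]$. Passing through a third index, we see that the measure defining $\mathcal A^2$ dominates $c'dt'/D(t)$ on $\{i\}\times[t,t+D(t)]$. Hence $\|\mathcal A-\mathcal A^2\|\le2-c''$. So $(1+\mathcal A)(2-\mathcal A)=2+\mathcal A-\mathcal A^2$ is inverted by a uniformly convergent Neumann series.
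\end{proof}

\section{Existence of solutions with a prescribed itinerary}\label{S:fixed}

\begin{prop}\label{P:exact}
There exist $B$ and $\delta=\delta(\eps)\to0$ such that the following holds for small $\eps$ and every $(a_n)\in\{0,1\}^\NN$. There are data as in Subsection \ref{SS:ansatz}, with $\sfp^*=\sfp$, for which the function \eqref{ansatz} satisfies $|\Box u|\lesssim\varpi^p$ for $t<T$, and
\[
\Box u=|u|^p\qquad\text{for }t_0\le t<T.
\]
Moreover, at any normalized time,
\begin{equation}\label{small}
\|\nabla_{t,x}(u-\WW)\|_{L^2(|x|\le3D)}=o(\sqrt\mu).
\end{equation}
\end{prop}

The accelerations are of order $\mu^2$, which is beyond the precision of Lemma \ref{L:expansion}. We therefore first solve the equation with an auxiliary force. We then use the balance of momentum to show that this force vanishes.

\subsection{The fixed point argument}
Let $\mathcal C$ be the set of all $(\sfp,\zeta,\beta,h,k)$ satisfying the bounds of Subsection \ref{SS:ansatz} and equivariant under the group $\{\gamma_j\}$. This means that $\beta_j=\beta_1$ and $h_j(\tau,\gamma_jy)=h_1(\tau,y)$ for $j\ge1$, and that $h_0$ and $k$ are invariant.

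We regard $\beta$ as a function of $\int_{t_0}^tdt/D\in\RR$, and $k$ as a function of $(\tau_0,y_0)$. With these conventions $\mathcal C$ is a product of fixed convex sets. We use the product topology for $(\sfp,\zeta)$, locally uniform convergence for $\beta$, and the weak-$*$ topology for $h$ and $k$. Then $\mathcal C$ is compact and metrizable.

Let $\cM^\flat m=\int_0^{1/\mu}\mathsf k(s,y)m(\tau-s)\,ds$. By \eqref{moment}, $\|V(\cM-\cM^\flat)m\|\lesssim\sqrt\mu\,\|m\|_\infty$. Let $\Pi$ be the projection of $\RR^3$ onto the closed ball of radius $\delta_0$. We map $(\sfp,\zeta,\beta,h,k)$ to $(\sfp^*,\zeta^*,\beta^*,h^*,k^*)$, where $\sfp^*$ is given by Proposition \ref{P:paths} and
\begin{align}
k^*&=|u|^p/\varpi^p,\notag\\
h_j^*&=h_j+\mathcal P_j\big(\mathcal N_j+V\cM^\flat(\ell h_j-m_j)-h_j\big),\notag\\
\beta^*&=\beta-\mathcal L^{-1}\Big(\frac{\dot\lambda_j-\ell_0h_j^*}{2\mu}\Big)_{0\le j\le4},\notag\\
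\zeta_n^*(\sigma)&=\Pi\bigg(\frac1\nu\int_{t_n}^{t_n+\Lambda_n\sigma/\nu}\one_{\cI_n}\Big(\frac{\ell'h_1^*}{\lambda_1}+\nu^2\nabla U(X)\Big)dt\bigg).\label{zetastar}
\end{align}

\step{Step 1. Invariance of $\mathcal C$.} Equivariance is preserved. By Lemma \ref{L:expansion} and Proposition \ref{P:linear},
\begin{equation}\label{hstar}
h_j^*=h_j+\mathcal P_j\big(f_j-(1-N_j)h_j+o(\mu)\big)=h_j^0+o(\mu).
\end{equation}
With Lemma \ref{L:field}, this allows us to fix $B$ so that $\|h_j^*\|\le B\mu$ and $|k^*|\le B$ for small $\eps$.

By \eqref{ellh0}, $\ell'h_1^*=o(\mu)$, so that $\eps\|(\zeta_n^*)'\|_\infty=o(1)$. By \eqref{ellh0} and \eqref{balance},
\[
\frac{\dot\lambda_j-\ell_0h_j^*}{2\mu}=q_j^2e^{2\beta_j}\dot\beta_j+1-\sum_{i\ne j}\frac{q_iq_j}{d_{ij}}e^{\beta_j(t)+\beta_i(t-d_{ij})}+o(1)=(\mathcal L\beta)_j+O(\delta^2)+o(1).
\]
Lemma \ref{L:delay} then gives $\|\beta^*\|_\infty+\|D\dot\beta^*\|_\infty\lesssim\delta^2+o(1)$.

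All these terms $o(1)$ are bounded by a quantity $\eps_1(\eps)\ge\mu$ that tends to $0$ and does not depend on $\delta$. We choose $\delta=\sqrt{\eps_1}$. Then $\mathcal C$ is mapped into itself for small $\eps$.

\step{Step 2. Continuity.} Fix $\eps$ and take a convergent sequence in $\mathcal C$. Locally, the curves converge in $C^1$, the scales and the changes of variables converge uniformly, and the $m_j$ converge weakly-$*$.

The sources in \eqref{ansatz} thus converge locally in the weak-$*$ sense. They are $O_\eps(|x|^{-\alpha-2})$, so the region $|x|\ge A$ contributes $O_\eps(A^{-\alpha})$ to $u$. By the energy inequality and Rellich's theorem, $u$ converges in $L^2_{\rm loc}$, and it is locally bounded. Hence $k^*$ and $\mathcal N_j$ converge weakly-$*$.

The same argument shows that $N_j$ is jointly weakly-$*$ continuous in the data and in its argument. With Proposition \ref{P:linear}(a), $h_j^*$ converges weakly-$*$. The convergence of $\beta^*$ follows from the series in Lemma \ref{L:delay}, and that of $\zeta^*$ from \eqref{zetastar}.

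\smallskip
By the Schauder--Tychonoff theorem there is a fixed point. At this point $\sfp^*=\sfp$ and $\dot\lambda_j=\ell_0h_j$. Since $\mathcal P_j$ is injective,
\begin{equation}\label{control}
\Box u=|u|^p+\sum_jg_j,\qquad g_j=\big[\chi_RV\cM^\flat(0,\mathbf c_j)\big]_j,\qquad\mathbf c_j=\ell'h_j-\lambda_j\ddot x_j=O(\delta\mu).
\end{equation}
In particular $|\Box u|\lesssim\varpi^p$. By symmetry, $\mathbf c_0=0$ and $\mathbf c_j=\gamma_j\mathbf c_1$ for $j\geq1$.

\subsection{Vanishing of the auxiliary force}

\step{Step 1. Proof of \eqref{small}.} By \eqref{bigball}, it suffices to estimate $\cR[\chi_Rh_j]_j$. By the Huygens principle we may restrict the source to a time interval of length $O(1/\mu)$ ending at the time considered. If $g$ is the restricted source and $\phi=\cR g$, then $\frac12\|\nabla_{t,x}\phi\|_{L^2}^2=\iint g\,\partial_t\phi$.

We split $h_j$ according to \eqref{hstar} and treat the two parts separately. For the part $o(\mu)$, summing the second bound of \eqref{uloc} over unit cubes gives $\iint g\,\partial_t\phi=o(\mu^2)\mu^{-1}$. For the part $h_j^0$, we have $|\phi|\lesssim\mu$, $\|g(t)\|_{L^1}\lesssim\mu$ and $\|\partial_tg(t)\|_{L^1}\lesssim\mu^{3/2}$. An integration by parts in time gives $\iint g\,\partial_t\phi=O(\mu^{3/2})$. This proves \eqref{small}.

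\step{Step 2. Balance of momentum.} Fix $n\ge0$ and rescale so that $\mu\Lambda_n=1$. Let $\psi=\chi((x-X)/(cD))$, with $c$ so small that the support of $\psi$ is at distance $\gtrsim D$ from the other centers. Let $P=-\int\psi\,\partial_tu\,\nabla u$. By \eqref{small} and \eqref{adm},
\begin{equation}\label{P}
P=M\dot X+o(\sqrt\mu)\quad\text{on }\cI_n.
\end{equation}
The function $u$ has locally finite energy, and $\Box u$ is locally bounded. So \eqref{control} gives
\begin{multline*}
\dot P=\int\Big((\nabla u\cdot\nabla\psi)\nabla u-\tfrac12|\nabla u|^2\nabla\psi\Big)\\
+\int\Big(\Big(\tfrac12(\partial_tu)^2+\frac{|u|^pu}{p+1}\Big)\nabla\psi-\partial_t\psi\,\partial_tu\,\nabla u\Big)-\int g_1\nabla u.
\end{multline*}
On the support of $\nabla\psi$ we have $|\nabla_{t,x}\psi|+|u|\lesssim\mu$, $\|\nabla\WW\|_{L^2}\lesssim\sqrt\mu$ and $\|\partial_t\WW\|_{L^2}=o(\sqrt\mu)$. By \eqref{small}, the second integral is $o(\mu^2)$. In the first one we may replace $u$ by $\WW$, with an error $o(\mu^2)$. It then becomes
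\[
-\int\psi\,\Delta\WW\,\nabla\WW=-12\pi\sum_{i\ne1}\sqrt{\lambda_1\lambda_i}\,\frac{x_1-x_i}{d_{1i}^3}+o(\mu^2)=-M\nu^2\nabla U(X)+o(\mu^2).
\]
Here the self-interaction of $W_1$ vanishes by parity. We also used \eqref{balance}, $\beta=o(1)$ and $3\pi\mu=M\nu^2$.

In the last integral we replace $u$ by $W_1$, $\chi_R$ by $1$, $\cM^\flat$ by $\cM$, and $\lambda_1^{-2\alpha}$ by $\lambda_1^{-1}$. By \eqref{uloc} and \eqref{moment}, each replacement costs $O(\mu\|\mathbf c_1\|_\infty)=o(\mu^2)$. Thus
\[
\int g_1\nabla u=\frac1{\lambda_1}\int V\nabla W\,\cM(0,\mathbf c_1)\,dy+o(\mu^2).
\]
The integral on the right is a convolution in $\tau_1$. Its kernel has total mass $M$ by \eqref{pairing}, and finite first moment by \eqref{moment}. Let $\mathcal J\subset\cI_n$ be an interval. Since $|\mathcal J|\lesssim\mu^{-3/2}$,
\[
\int_{\mathcal J}\int g_1\nabla u=M\int_{\mathcal J}\Big(\frac{\ell'h_1}{\lambda_1}-\ddot X\Big)dt+o(\sqrt\mu).
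\]
We integrate $\dot P$ over $\mathcal J$ and use \eqref{P}. The terms containing $\ddot X$ cancel, and we are left with
\[
\int_{\mathcal J}\Big(\frac{\ell'h_1}{\lambda_1}+\nu^2\nabla U(X)\Big)dt=o(\sqrt\mu).
\]

\step{Step 3. Conclusion of the proof.} The argument of $\Pi$ in \eqref{zetastar} is therefore $o(1)$, and $\Pi$ acts as the identity for small $\eps$. Comparing \eqref{zetastar} with \eqref{forced} gives $\mathbf c_1=0$ on every $\cI_n$. The operator $\cM^\flat$ has memory $1/\mu$, whereas the inner time between the beginning of $\cI_0$ and $t_0$ is $\simeq\mu^{-3/2}$. So $g_j=0$ for $t\ge t_0$, and Proposition \ref{P:exact} is proved.\qed

\section{Collapse at the self-similar rate}\label{S:collapse}

\subsection{Blow-up in finite time}
So far the $\Lambda_n$ might stay constant or grow. We exclude this by showing that each oscillation radiates a definite fraction of the energy.

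\begin{prop}\label{P:collapse}
For small $\eps$ there are $C_\eps,c_\eps>0$, independent of $(a_n)$, such that the solution of Proposition \ref{P:exact} satisfies
\[
\Lambda_n\le C_\eps e^{-c_\eps(n-n_0)}\Lambda_{n_0}\qquad(n\ge n_0\ge0).
\]
In particular $T<\infty$, and $C_\eps^{-1}D(t)\le T-t\le C_\eps D(t)$ for $t\ge t_0$.
\end{prop}

\begin{proof}
Put $e_n=(\mu\Lambda_n)^{1-2\alpha}$. This is the unit of energy on $[t_n,t_{n+1}]$, so estimates on this interval may be proved with $\mu\Lambda_n=1$. Let $g=\Box u$ and $\psi=\chi(x/(KD))$, where $K\ge3$ is a large constant. We take $\eps$ small depending on $K$. For $n_1\ge n_0+3$, let
\[
\phi=\cR\big(\one_{[t_{n_0},t_{n_1}]}\psi g\big),\qquad\phi_{\rm old}=\cR\big(\one_{t<t_{n_0}}\psi g\big),\qquad\phi_{\rm far}=\cR\big((1-\psi)g\big).
\]
The energy identity for $\phi$ reads
\begin{equation}\label{energy}
\frac12\|\nabla_{t,x}\phi(t_{n_1})\|_{L^2}^2=\int_{t_{n_0}}^{t_{n_1}}\!\!\int\psi|u|^p\,\partial_t(u-\phi_{\rm old}-\phi_{\rm far}).
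\end{equation}

\step{Step 1. Upper bound.} In the term containing $\partial_tu$ we integrate by parts in time. The boundary term at $t_n$, for $n\in\{n_0,n_1\}$, is
\[
\int\psi\,\frac{|u|^pu}{p+1}=\Big(\frac56\int W^6+o(1)\Big)e_n=\Big(\frac52M+o(1)\Big)e_n.
\]
At a normalized time, $|\partial_t\psi|\lesssim\mu^{3/2}$, and $|u|\lesssim\mu$ on the support of $\partial_t\psi$. So the remaining term is $O(K^3\mu^3)e_n$ on $[t_n,t_{n+1}]$.

By the Huygens principle, the term containing $\phi_{\rm old}$ involves only times $t_{n_0}+O(KD(t_{n_0}))$. It is therefore at most $C_\eps e_{n_0}$.

For $\phi_{\rm far}$, apply \eqref{huygens} to a unit ball meeting the support of $\psi$, at a normalized time. On the shell of radius $\rho$, the source is $O(\Gamma_\infty)$ and is supported in $|x'|\gtrsim K/\mu+\rho$. This gives the bound
\[
C\mu^{3-\alpha}\int_0^\infty(K/\mu+\rho)^{-\alpha-1}d\rho\le CK^{-\alpha}\mu^3.
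\]
The sum of the norms $\|\psi g\|_{L^2}$ over unit cubes is at most $C$. So this term contributes at most $CK^{-\alpha}\mu^{3/2}e_n$ on $[t_n,t_{n+1}]$, with $C$ independent of $K$.

\step{Step 2. Lower bound.} In $\{|x|\le2D\}$, at time $t_{n_1}$, we have $\phi_{\rm old}=0$, and the energy of $\phi_{\rm far}$ is $o(e_{n_1})$. By \eqref{small}, this ball contributes $(\frac{15}2M+o(1))e_{n_1}$ to the left side of \eqref{energy}.

After $t_{n_1}$, $\phi$ is a free wave, so its energy in $\{|x|\ge2D(t_{n_1})+t-t_{n_1}\}$ does not increase. For large $|x|$, the spherical mean of $\phi$ is $A(t-|x|)/|x|$, where
\[
A(s)=\frac1{8\pi}\int_{-1}^1\!\int\big(\one_{[t_{n_0},t_{n_1}]}\psi g\big)(s+\vartheta|x'|,x')\,dx'\,d\vartheta.
\]
Hence the exterior of the ball contributes at least $2\pi\int_{s\le t_{n_1-1}}A'(s)^2\,ds$.

Let $n_0<n\le n_1-2$, $s\in[t_n,t_{n+1}]$ and $\mu\Lambda_n=1$. The cutoff in time then plays no role. In the $j$-th source of \eqref{ansatz}, use the variable $x'-x_j(s+\vartheta|x'|)$, whose Jacobian is $1+O(\sqrt\mu)$. The source $k\Gamma$ contributes $o(1)$ by \eqref{Gamma}. We find
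\[
A(s)=\sqrt3\sum_j\lambda_j(s)^{1/2}+o(1)=\sqrt{3\mu}\,Q(X(s))+o(1).
\]
By Proposition \ref{P:paths}(b), $A$ varies by at least a fixed constant on $[t_n,t_{n+1}]$, which has length $\simeq\mu^{-3/2}$. By the Cauchy--Schwarz inequality, this interval contributes at least $c\mu^{3/2}e_n$, with $c$ independent of $K$.

\step{Step 3. Conclusion.} We have obtained
\[
c\mu^{3/2}\sum_{n=n_0+1}^{n_1-2}e_n+Me_{n_1}\le C_\eps e_{n_0}+\big(CK^{-\alpha}+o(1)\big)\mu^{3/2}\sum_{n=n_0}^{n_1-1}e_n.
\]
Choose $K$ large and then $\eps$ small, and recall that $e_{n_1-1}\simeq e_{n_1}$. Letting $n_1\to\infty$ gives $\sum_{n\ge n_0}e_n\le C_\eps e_{n_0}$ for every $n_0$. So these tail sums decay geometrically. Since $p>5$, the exponent $1-2\alpha$ is positive, and the bound on $\Lambda_n$ follows. The last assertion follows from $t_{n+1}-t_n\simeq\Lambda_n/\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{T:symbolic}}
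Here constants may depend on $\eps$, but not on $(a_n)$.

\step{Step 1. Two-sided itineraries.} For $l\in\NN$, apply Propositions \ref{P:exact} and \ref{P:collapse} to $(a_{n-l})_{n\ge0}$. Translate and rescale so that $T=0$ and the $l$-th crossing occurs at time $-1$, and number the crossings from this one. We obtain functions $u^l=\cR g^l$ with $|g^l|\lesssim(D^l+|x|)^{-\alpha-2}$. On intervals that exhaust $(-\infty,0)$, we have $g^l=|u^l|^p$ and $D^l\simeq|t|$.

Along a subsequence, the curves converge in $C^1_{\rm loc}$, and the scales and crossing times converge. As in the proof of continuity in Section \ref{S:fixed}, $u^l$ converges in $L^2_{\rm loc}$ along a further subsequence. The limit satisfies
\[
u=\cR|u|^p,\qquad0\le u\lesssim(|t|+|x|)^{-\alpha}.
\]
Properties (ii) and (iii) follow from \eqref{adm}, \eqref{uloc} and Proposition \ref{P:paths}, with $C_0$ independent of $\eps$. By (ii), $u\gtrsim|t|^{-\alpha}$ in a cone $\{|x|\le c|t|\}$. Inserting this in $u=\cR u^p$ gives the lower bound in (i).

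\step{Step 2. Regularity.} With $\varrho=|t|+|x|$, we claim that
\[
\|\nabla_x^k\nabla_{t,x}u(t)\|_{L^2(B(x,\varrho/10))}\lesssim_k\varrho^{1/2-\alpha-k}\qquad(k\ge0).
\]
On the shell of radius $\rho$ in \eqref{huygens} we have $|t-\rho|+|x'|\simeq\varrho+\rho$. This shell has volume $O(\varrho(\varrho+\rho)^2)$, which gives the case $k=0$.

Let $k\ge1$, and assume the claim up to $k-1$. By Moser's inequality and the two-sided bound on $u$, the $L^2$ norm of $\nabla_x^k(u^p)$ on the shell is $O((\varrho+\rho)^{-1/2-\alpha-k})$. Then \eqref{huygens} gives the claim for $k$.

Sobolev's inequality and the equation now give (i). In particular $u$ extends smoothly to $\mathcal H$.\qed

\subsection{Proof of Theorem \ref{T:chaos}}\label{SS:entropy}
Say that a solution on $\mathcal H$ \emph{has itinerary $(a_n)$} if it satisfies (i)--(iii), \eqref{adm}, and
\begin{equation}\label{transversal}
t_{n+1}-t_n\simeq D(t_n)/\nu,\qquad D\simeq D(t_n)\text{ on }[t_n,t_{n+1}],\qquad|z(t)|\ge c\nu\dist(t,\{t_n\}),
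\end{equation}
with the constants obtained above. Then $|t_n|\ge e^{-\kappa n}$ for $n\ge0$, for some $\kappa=\kappa(\eps)$. By the Arzel\`a--Ascoli theorem, the set of pairs formed by a solution and an itinerary of it is compact.

\step{Step 1. Separation of orbits.} Let $u,\tilde u$ have itineraries $(a_i),(\tilde a_i)$. We claim that there are $\eta,A>0$, depending only on $\eps$, with the following property. If
\[
\sup_{|x|\le A}|S_su-S_s\tilde u|(-1,x)\le\eta\qquad\text{for }0\le s\le\kappa(n+1),
\]
then $a_i=\tilde a_i$ for $0\le i<n$.

Take $A$ large and $\eta$ small. Comparing the peaks of $u$ and $\tilde u$ by means of (ii), we get $D\simeq\tilde D$ on the time interval considered. We also find that $X(t)$ is within $O(\eps D)$ of one of the points $\tilde x_j(t)$. These implicit constants do not depend on $\eps$. By continuity $j$ is independent of $t$, and \eqref{winding} at $t=-1$ forces $j=1$.

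By \eqref{transversal}, the crossing times then correspond in order, up to errors $O(\eps D/\nu)$. Suitable determinations of the two polar angles stay within $O(\eps)$ of each other. The claim now follows from \eqref{winding}.

\step{Step 2. The set of blow-up limits.} Let $u$ have itinerary $(a_n)$. By (i), $\mathcal T(u)$ is compact and invariant. The rescaling of $u$ that sends $t_n$ to $-1$ has the shifted itinerary $(a_{n+i})_i$. So every element of $\mathcal T(u)$ is a rescaling of a solution whose itinerary is a limit of forward shifts of $(a_n)$, and every such limit occurs.

No element of $\mathcal T(u)$ is self-similar. Otherwise the comparison of peaks would keep $X(t)/|t|$ within relative distance $O(\eps)$ of $X(-1)$, which contradicts \eqref{transversal}. Also, by Step 1, a solution determines its itinerary. Sequences with different uniform densities of ones therefore give disjoint sets $\mathcal T(u)$, as stated in the introduction.

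Now choose $(a_n)$ so that $(a_n)_{n\ge0}$ contains every finite word. Then every element of $\{0,1\}^\ZZ$ is the itinerary of an element of $\mathcal T(u)$. By Step 1, $\mathcal T(u)$ contains $2^n$ orbits that are $\eta$-separated within time $\kappa(n+1)$. Its topological entropy is thus at least $\kappa^{-1}\log2$.

\step{Step 3. Compactly supported data.} Multiply $(u,\partial_tu)(-1)$ by $\chi(x/\rho)$, with $\rho$ large. In $\{|x|\ge\rho-3\}$ the new data are $O(\rho^{-\alpha})$ in $C^3\times C^2$. Iteration in Kirchhoff's formula gives a small classical solution on $[-1,0]\times\{|x|\ge\rho-2\}$, which vanishes for large $|x|$. By finite speed of propagation it agrees with $u$ where $|x|\le\rho-1$. Gluing it to $u$ gives a classical solution on $\mathcal H\cap\{t\ge-1\}$ that equals $u$ near the origin. This solution has all the required properties.\qed

\begin{thebibliography}{99}

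\bibitem{Ag} S. Agmon, {\it Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci., \textbf{2} (1975), 151--218.

\bibitem{AM} C. Antonini and F. Merle, {\it Optimal bounds on positive blow-up solutions for a semilinear wave equation}, Int. Math. Res. Not., (2001), no. 21, 1141--1167.

\bibitem{Ar} V. I. Arnold, {\it Mathematical Methods of Classical Mechanics}, 2nd ed., Springer, 1989.

\bibitem{AA} S. Aubry and G. Abramovici, {\it Chaotic trajectories in the standard map. The concept of anti-integrability}, Physica D, \textbf{43} (1990), 199--219.

\bibitem{BG} M. Beceanu and M. Goldberg, {\it Strichartz estimates and maximal operators for the wave equation in $\RR^3$}, J. Funct. Anal., \textbf{266} (2014), 1476--1510.

\bibitem{BE} G. Bianchi and H. Egnell, {\it A note on the Sobolev inequality}, J. Funct. Anal., \textbf{100} (1991), 18--24.

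\bibitem{BCT} P. Bizo\'n, T. Chmaj and Z. Tabor, {\it On blowup for semilinear wave equations with a focusing nonlinearity}, Nonlinearity, \textbf{17} (2004), 2187--2201.

\bibitem{BMW} P. Bizo\'n, D. Maison and A. Wasserman, {\it Self-similar solutions of semilinear wave equations with a focusing nonlinearity}, Nonlinearity, \textbf{20} (2007), 2061--2074.

\bibitem{CIP} M. Cadiot, A. D. Ionescu and S. Palasek, {\it Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.

\bibitem{Ch} M. W. Choptuik, {\it Universality and scaling in gravitational collapse of a massless scalar field}, Phys. Rev. Lett., \textbf{70} (1993), 9--12.

\bibitem{DD} W. Dai and T. Duyckaerts, {\it Self-similar solutions of energy-supercritical focusing wave equations in all dimensions}, arXiv:2004.08802.

\bibitem{DFM} M. del Pino, P. Felmer and M. Musso, {\it Two-bubble solutions in the super-critical Bahri--Coron's problem}, Calc. Var. Partial Differential Equations, \textbf{16} (2003), 113--145.

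\bibitem{DS} R. Donninger and B. Sch\"orkhuber, {\it On blowup in supercritical wave equations}, Comm. Math. Phys., \textbf{346} (2016), 907--943.

\bibitem{EF} J. Eggers and M. A. Fontelos, {\it A catalogue of singularities}, arXiv:0711.0442.

\bibitem{EIH} A. Einstein, L. Infeld and B. Hoffmann, {\it The gravitational equations and the problem of motion}, Ann. of Math., \textbf{39} (1938), 65--100.

\bibitem{FP} D. L. Ferrario and A. Portaluri, {\it On the dihedral $n$-body problem}, arXiv:0707.3598.

\bibitem{GK} Y. Giga and R. V. Kohn, {\it Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math., \textbf{38} (1985), 297--319.

\bibitem{GHW} I. Glogi\'c, D. Hilditch and D. Wallauch, {\it Existence and stability of discretely self-similar blowup for a wave maps type equation}, arXiv:2512.16623.

\bibitem{GS} I. Glogi\'c and B. Sch\"orkhuber, {\it Co-dimension one stable blowup for the supercritical cubic wave equation}, arXiv:1810.07681.

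\bibitem{JM} J. Jendrej and Y. Martel, {\it Construction of multi-bubble solutions for the energy-critical wave equation in dimension 5}, arXiv:1907.06885.

\bibitem{Ka} I. Kadar, {\it Construction of multi-soliton solutions for the energy critical wave equation in dimension 3}, arXiv:2409.05267.

\bibitem{KW} O. Kavian and F. B. Weissler, {\it Finite energy self-similar solutions of a nonlinear wave equation}, Comm. Partial Differential Equations, \textbf{15} (1990), 1381--1420.

\bibitem{Ki} J. Kim, {\it On self-similar blow up for energy supercritical semilinear wave equation}, arXiv:2211.13699.

\bibitem{MM} Y. Martel and F. Merle, {\it Construction of multi-solitons for the energy-critical wave equation in dimension 5}, arXiv:1504.01595.

\bibitem{MZ} F. Merle and H. Zaag, {\it Determination of the blow-up rate for a critical semilinear wave equation}, Math. Ann., \textbf{331} (2005), 395--416.

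\bibitem{Mo} J. Moser, {\it Stable and Random Motions in Dynamical Systems}, Princeton University Press, 1973.

\bibitem{Os} M. Ostermann, {\it Stable blowup for focusing semilinear wave equations in all dimensions}, arXiv:2304.08187.

\bibitem{Ta} T. Tao, {\it Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE, \textbf{9} (2016), 1999--2030.

\end{thebibliography}

\end{document}
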